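\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tmix}{t_{\textup{mix}}}
\newcommand{\TV}[1]{\lVert #1\rVert_{\textup{TV}}}
\numberwithin{equation}{section}

\title{Polynomial mixing times for driven interfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
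We bound the time which a randomly growing interface needs to reach its steady state. For the corner growth, single-step and restricted solid-on-solid models on the $d$-dimensional torus of side length $L$, we show that the mixing time is at most of order $L^{d+2}\log^2L$. This holds in every dimension, at every non-frozen slope, and for any two distinct rates of deposition and evaporation. The bound follows from a general inequality: an attractive interface on $n$ sites with single-site updates, total jump rate $\Lambda$, oscillation $D$ and speed $v\neq0$ mixes within a time of order $\Lambda D^2v^{-2}\log^2(2nD)$. The powers of $\Lambda$, $D$ and $v$ cannot be improved. As a second application, live and strongly connected Markovian marked graphs mix in a time polynomial in the numbers of vertices and tokens.
\end{abstract}

\maketitle

\section{Introduction}

Randomly growing surfaces are basic examples of systems out of equilibrium. In the simplest lattice models, unit cubes are added to a surface at rate $p$ and removed at rate $q$, subject to a constraint on the local slope. Examples are the \textbf{corner growth model}, the \textbf{single-step model} \cite{FT} and the \textbf{restricted solid-on-solid model} \cite{KK}. For $p\neq q$, they are the standard discrete models for the theory of Kardar, Parisi and Zhang \cite{KPZ}. On a torus of side length $L$, the surface moves vertically forever, while its shape converges to a steady state. The time needed for this is predicted to be of order $L^z$, where $z$ is called the \textbf{dynamic exponent}.

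In dimension $d=1$, the first two models are the asymmetric exclusion process on a circle, whose steady state is uniform. For $d\geq2$, the steady states are not known, and they are expected to be much rougher than the equilibrium Gibbs measures; see the survey \cite{T18}. The chains are not reversible, and to the best of our knowledge, no polynomial bound on their mixing times was available.

In this paper, we prove such a bound in all dimensions. It requires no information on the steady state. We show that an attractive interface must mix quickly whenever it moves quickly.

\subsection{Model and results}\label{sec:Model}

Let $V$ be a set of $n$ sites, and let $\cH\subseteq\Z^V$ be a non-empty set of \textbf{height functions} which is invariant under adding integer constants. The class $[h]$ of $h\in\cH$ modulo constants is its \textbf{shape}. We always assume that the set $\Omega$ of shapes is finite. Writing $\one_x$ for the indicator of a site $x$, an \textbf{interface dynamics} is the Markov chain $(h_t)_{t\geq0}$ on $\cH$ with generator
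\begin{equation*}
\cL=\sum_{x\in V}\cL_x,\qquad \cL_xG(h)=c_x^+(h)\big[G(h+\one_x)-G(h)\big]+c_x^-(h)\big[G(h-\one_x)-G(h)\big].
\end{equation*}
The rates $c_x^\pm(h)\geq0$ depend only on $[h]$, and they vanish unless the move is \textbf{allowed}, meaning that $h\pm\one_x\in\cH$. The dynamics is \textbf{attractive} if for all $h,g\in\cH$ and $x\in V$
\begin{equation}\label{eq:Attractive}
h\leq g\ \text{ and }\ h(x)=g(x)\qquad\Longrightarrow\qquad c_x^+(h)\leq c_x^+(g)\ \text{ and }\ c_x^-(h)\geq c_x^-(g).
\end{equation}
The \textbf{shape process} $([h_t])_{t\geq0}$ is a Markov chain on $\Omega$, with semigroup denoted by $(P_t)$. If it has a unique stationary distribution $\mu$, its $\boldsymbol{\varepsilon}$\textbf{-mixing time} is
\begin{equation*}
\tmix(\varepsilon):=\inf\Big\{t\geq0\colon\max_{\eta\in\Omega}\TV{P_t(\eta,\cdot)-\mu}\leq\varepsilon\Big\}.
\end{equation*}

Our main examples live on the torus $\T_L=(\Z/L\Z)^d$. Fix a finite set $\cE\subseteq\Z^d$ which generates $\Z^d$ as a semigroup, integers $(\kappa(u))_{u\in\cE}$, and some $\delta\in(0,1]$. A slope $\rho\in\R^d$ is \textbf{admissible} if $L\rho\in\Z^d$ and $\rho\cdot u\leq\kappa(u)-\delta$ for all $u\in\cE$. We let $\cH_{L,\rho}$ be the set of all $h\colon\Z^d\to\Z$ with
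\begin{equation}\label{eq:Constraints}
h(x+u)-h(x)\leq\kappa(u)\quad\text{and}\quad h(x+Lz)=h(x)+L\rho\cdot z\qquad\text{for all }x,z\in\Z^d,\ u\in\cE.
\end{equation}
Such a function is determined by its values on $\{0,\dots,L-1\}^d$, which we identify with $V=\T_L$. The three models above correspond to the following constraints.
\begin{itemize}
\item Restricted solid-on-solid: $|h(x+e_i)-h(x)|\leq1$ for all unit vectors $e_i$.
\item Single-step: $h(x+e_i)-h(x)\in\{0,1\}$ for all $i$. Equivalently, the function $2h(x)-\sum_ix_i$ has increments $\pm1$.
\item Corner growth: $h(x+u)-h(x)\in\{0,1\}$ for $u\in\{e_1,\dots,e_d,e_1+\dots+e_d\}$. For $d=2$, the shapes are the lozenge tilings of the torus with given slope.
\end{itemize}

\begin{thm}\label{thm:Growth}
Let $p,q\geq0$ with $p\neq q$. Consider the dynamics on $\cH_{L,\rho}$ in which allowed upward moves have rate $p$ and allowed downward moves have rate $q$. There exists $C=C(d,\cE,\kappa,\delta,p,q)$ such that for all $L\geq C$ and all admissible slopes, the shape process has a unique stationary distribution, and for all $\varepsilon\in(0,1)$
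\begin{equation}\label{eq:TorusBound}
\tmix(\varepsilon)\leq CL^{d+2}\log^2(L/\varepsilon).
\end{equation}
\end{thm}

Every non-zero eigenvalue of the generator of the shape process has real part at most $-(\log2)/\tmix(1/4)$. Hence, we get $z\leq d+2$, whether the dynamic exponent is defined by the mixing time or by the spectral gap.

The bound persists in the presence of interactions. For $K\geq1$ and $F\in\R$, we call an attractive dynamics on $\cH_{L,\rho}$ \textbf{$\boldsymbol{(K,F)}$-driven} if all allowed moves have rates in $[1/K,K]$, and there exists an energy $H\colon\cH_{L,\rho}\to\R$, depending only on the shape, such that
\begin{equation}\label{eq:Driven}
\frac{c_x^+(h)}{c_x^-(h+\one_x)}=e^{F-H(h+\one_x)+H(h)}\quad\text{and}\quad|H(h)-H(g)|\leq K\,\big|\{y\in\T_L\colon h(y)\neq g(y)\}\big|
\end{equation}
for all allowed moves $h\to h+\one_x$ and all $g,h$. An example is the Metropolis dynamics with driving force $F$ for a convex nearest-neighbor gradient potential, at any positive temperature. The rates need not be invariant under translations of the torus.

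\begin{thm}\label{thm:Driven}
Let $F\neq0$. The conclusion of Theorem \ref{thm:Growth} holds for every $(K,F)$-driven dynamics, with $C=C(d,\cE,\kappa,\delta,K,F)$.
\end{thm}

Both theorems follow from an inequality which involves no geometry. For a general attractive dynamics, define the \textbf{total rate} and the \textbf{oscillation} by
\begin{equation*}
\Lambda:=\max_{h\in\cH}\sum_{x\in V}\big(c_x^+(h)+c_x^-(h)\big),\qquad D:=1\vee\max_{h,g\in\cH}\big(\max(g-h)-\min(g-h)\big).
\end{equation*}
By Lemma \ref{lem:Corrector} below, the \textbf{speed} $v:=\lim_{t\to\infty}t^{-1}\E_h[h_t(x)]$ exists and depends neither on $h$ nor on $x$.

\begin{thm}\label{thm:General}
For every attractive interface dynamics with $v\neq0$, the shape process has a unique stationary distribution, and for all $\varepsilon\in(0,1)$
\begin{equation}\label{eq:General}
\tmix(\varepsilon)\leq\frac{8\Lambda D^2}{v^2}\log^2\Big(\frac{en(D+1)}{\varepsilon}\Big).
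\end{equation}
\end{thm}

In Section \ref{sec:Sharp}, we show that the powers of $\Lambda$, $D$ and $v$ in \eqref{eq:General} are optimal, and that the condition $v\neq0$ is needed.

Our last result concerns \textbf{marked graphs}, also called event graphs, which model fork-join networks and production lines with blocking. Tokens are placed on the arcs of a directed graph without loops. If every arc entering a vertex $x$ carries a token, then $x$ fires at rate $r_x$. It removes one token from each incoming arc and adds one to each outgoing arc. The initial marking is \textbf{live} if every directed cycle carries a token.

\begin{cor}\label{cor:Marked}
Consider a strongly connected marked graph with $n\geq2$ vertices, rates $r_x\in[1,r]$, and a live initial marking with $N$ tokens. The Markov chain of markings has a unique stationary distribution, and for all $\varepsilon\in(0,1)$
\begin{equation*}
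\tmix(\varepsilon)\leq32\,rn^3N^2\log^2\big(en(2N+1)/\varepsilon\big).
\end{equation*}
\end{cor}

\subsection{Difference between moving and standing interfaces}

The time $\Lambda D^2/v^2$ has the following heuristic explanation. Changing all rates by a factor $1+(\Lambda t)^{-1/2}$ has only a bounded effect on the law of the trajectory up to time $t$, but it displaces the interface by about $|v|\sqrt{t/\Lambda}$. The position of a moving interface must therefore fluctuate at least on this scale. At times of order $\Lambda D^2/v^2$, the fluctuations exceed $D$, so that two copies of the interface can sweep through each other.

An interface with zero speed has no such source of fluctuations, and it may be trapped for a very long time. For instance, local reversible dynamics for proper $3$-colorings of the torus, which are closely related to the single-step model with $p=q$, mix exponentially slowly in high dimensions \cite{GR}.

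\subsection{Related work}

Mixing times of reversible interface dynamics have been studied in depth. For lozenge tilings of planar domains, polynomial bounds go back to Luby, Randall and Sinclair \cite{LRS} and Wilson \cite{W}; see \cite{AT,LT} for recent results. The closest earlier results for biased surfaces in dimension $d\geq2$ are by Greenberg, Pascoe and Randall \cite{GPR} for large bias, and by Caputo, Martinelli and Toninelli \cite{CMT} for plane partitions with any bias. They concern surfaces in a box. There, the chain is reversible, and the surface comes to rest close to the maximal configuration. On the torus, there is no maximal configuration, and the motion does not stop.

For non-reversible dynamics, sharp results are available in one dimension. Schmid and Sly show that the totally asymmetric exclusion process on the circle, at a fixed density, mixes in a time of order $L^{3/2}$ \cite{SS}; see also \cite{GNS} for open boundaries. For that model, \eqref{eq:TorusBound} is weaker than what is known. In higher dimensions, hydrodynamic limits are known for totally asymmetric growth \cite{R}, variance bounds for the restricted solid-on-solid model are given in \cite{Su}, and some anisotropic models with long jumps have explicit stationary measures \cite{T17}. These results do not bound mixing times.

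For marked graphs, Bouillard and Gaujal give perfect sampling algorithms and compare their running times experimentally \cite{BG}. We are not aware of an earlier polynomial bound for general marked graphs. Finally, Theorem \ref{thm:General} is a random and quantitative counterpart of Middleton's theorem that a deterministic order-preserving interface has a unique sliding state \cite{M}.

\subsection{Main ideas for the proofs}

We couple two ordered interfaces so that they move independently wherever they do not touch. Couplings of this kind are used for reversible one-dimensional interfaces, where the area between the two copies is controlled by martingale methods; see Lacoin \cite{La}. In our setting, the drift of the area has no sign. We replace the area by the difference of a corrected height $\Phi$, whose drift is exactly $v$ in every configuration.

It remains to show that this difference fluctuates. The heuristic above is known in physics as the kinetic uncertainty relation \cite{DB}, and a rescaling of waiting times is used for mixing times in \cite{SS}. The principle that separated parts of a driven system accumulate independent fluctuations, until one overtakes the other, appears in Elboim and Schmid \cite{ES} for the two boundaries of an exclusion process. In general, however, two copies may agree on all sites which drive the motion and still differ elsewhere. To exclude this, we introduce a second height functional $\Psi$, which weights each site by its contribution to the speed. Small fluctuations force the values of $\Psi$ on the two copies to be close. We then let a fair coin decide which of the two initial shapes is placed on top. After this symmetrization, all height functionals give the same expected difference, and so the copies must be close at every site.

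On the torus, we also need a lower bound on the speed which is uniform in $L$. We compare the interface with reversible chains in small tent-shaped regions, where a volume term dominates energy and entropy. The local estimates are combined using exponential weights. Similar ingredients are used for surfaces in a box in \cite{CMT,GPR}.

\subsection{Outline of the paper}

Section \ref{sec:Couplings} introduces the coupling and the corrected height. Theorem \ref{thm:General} is proved in Section \ref{sec:Upper}. In Section \ref{sec:Speed}, we bound the speed on the torus and deduce Theorems \ref{thm:Growth} and \ref{thm:Driven}. Section \ref{sec:Marked} treats marked graphs and gives the examples on sharpness.

\subsection{Open questions}

We do not expect the exponent in \eqref{eq:TorusBound} to be optimal. For the corner growth model with $d=2$, simulations and scaling relations suggest $z\approx1.6$; see \cite{T18}.

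\begin{question}
For $d=2$ and $p\neq q$, is the mixing time in Theorem \ref{thm:Growth} at most of order $L^2$? Does a polynomial bound hold for the driven solid-on-solid model with unbounded gradients, started from a flat surface?
\end{question}

\subsection{Constant policy}

Sections \ref{sec:Couplings} and \ref{sec:Upper} contain no hidden constants. In Section \ref{sec:Speed}, the letters $c$ and $C$ stand for positive numbers which depend only on $d,\cE,\kappa,\delta,K,F$, and may differ between occurrences. Numbered constants keep their values.

\section{Couplings for attractive interfaces}\label{sec:Couplings}

In this section and the next, we fix an attractive interface dynamics.

\subsection{The contact coupling}

For $h\leq g$, a site $x$ is a \textbf{contact site} if $h(x)=g(x)$. In the \textbf{contact coupling}, the two interfaces move independently at all other sites, each with its own rates. At a contact site $x$, the transitions are
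\begin{equation*}
(h,g)\longrightarrow\begin{cases}
(h+\one_x,\,g+\one_x)&\text{at rate }c_x^+(h),\\
(h,\,g+\one_x)&\text{at rate }c_x^+(g)-c_x^+(h),\\
(h-\one_x,\,g-\one_x)&\text{at rate }c_x^-(g),\\
(h-\one_x,\,g)&\text{at rate }c_x^-(h)-c_x^-(g).
\end{cases}
\end{equation*}
These rates are non-negative by \eqref{eq:Attractive}, and both marginals follow the interface dynamics. The order $h\leq g$ is preserved, since a transition changes $g-h$ by at most one, at a single site, and cannot decrease it at a contact site. The total rate of all transitions is at most $2\Lambda$.

As we are only interested in shapes, we may keep the two copies in contact. Let
\begin{equation*}
\cP:=\{(h,g)\in\cH^2\colon\min(g-h)=0\}.
\end{equation*}
The \textbf{lowered coupling} is the chain on $\cP$ which performs the transitions of the contact coupling, and replaces $g$ by $g-1$ whenever a transition leaves no contact site. Modulo a common constant added to $h$ and $g$, this is a finite Markov chain. We denote its generator by $\cG$. Lowering does not change the shape of $g$, so both $([h_t])$ and $([g_t])$ are copies of the shape process.

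\subsection{The speed and the corrected height}

A function $G\colon\cH\to\R$ is a \textbf{height functional} if $G(h+1)=G(h)+1$ for all $h$. Note that the difference of two height functionals is a function on $\Omega$.

\begin{lem}\label{lem:Corrector}
The speed $v$ exists, does not depend on $h$ or $x$, and satisfies $|v|\leq\Lambda$. Moreover, there is a non-decreasing height functional $\Phi$ with $\cL\Phi(h)=v$ for all $h\in\cH$.
\end{lem}

\begin{proof}
Let $A(h):=n^{-1}\sum_xh(x)$. Then $\cL A$ is a function on $\Omega$, bounded in absolute value by $\Lambda$, and
\begin{equation*}
\E_h[A(h_t)]=A(h)+\int_0^tP_s\cL A([h])\,ds.
\end{equation*}
Since the shape process is a finite chain in continuous time, $P_s\cL A$ converges exponentially fast as $s\to\infty$. For $h,g\in\cH$, choose $k\in\Z$ with $h-k\leq g\leq h+k$. The contact coupling gives $|\E_g[A(h_t)]-\E_h[A(h_t)]|\leq k$ for all $t$. Hence, the limit of $P_s\cL A$ is a constant, which we call $v$. Set
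\begin{equation*}
\Phi(h):=\lim_{t\to\infty}\big(\E_h[A(h_t)]-vt\big)=A(h)+\int_0^\infty\big(P_s\cL A([h])-v\big)\,ds.
\end{equation*}
The first expression and the contact coupling show that $\Phi$ is a non-decreasing height functional. The second one gives $\cL\Phi=\cL A+(v-\cL A)=v$. Finally, $h(x)-A(h)$ is bounded on $\cH$, so $t^{-1}\E_h[h_t(x)]\to v$.
\end{proof}

We call $\Phi$ the \textbf{corrected height}, and $w_x:=\cL_x\Phi$ the \textbf{influence} of the site $x$. The influences depend only on the shape, and
\begin{equation}\label{eq:InfluenceSum}
\sum_{x\in V}w_x(h)=v\qquad\text{for all }h\in\cH.
\end{equation}

\section{Upper bound on the mixing time for moving interfaces}\label{sec:Upper}

Throughout this section, we assume that $v\neq0$.

\subsection{Strategy for the proof of Theorem \ref{thm:General}}

For $(h,g)\in\cP$, we define the \textbf{gap}
\begin{equation*}
M=M(h,g):=\Phi(g)-\Phi(h).
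\end{equation*}
Since $h\leq g\leq h+D$, we have $M\in[0,D]$. Enumerate the transitions of the contact coupling from $(h,g)$ which have a positive rate. Let $r_i$ be the rate of transition $i$, let $x_i$ be its site, and let $\Delta_i$ be the change of $\Phi(g)-\Phi(h)$ that it causes, before a possible lowering. Before lowering, the new pair satisfies $h\leq g\leq h+D+1$, and so $M+\Delta_i\in[0,D+1]$. As the marginals have the correct rates, \eqref{eq:InfluenceSum} gives
\begin{equation}\label{eq:ZeroDrift}
\sum_{i\colon x_i=x}r_i\Delta_i=w_x(g)-w_x(h)\qquad\text{and}\qquad\sum_ir_i\Delta_i=0.
\end{equation}
Lowering decreases the gap by one. Thus, $\cG M\leq0$. We measure the fluctuations of the gap by
\begin{equation*}
J=J(h,g):=\sum_ir_i|\Delta_i|.
\end{equation*}

Fix two shapes $\eta,\zeta\in\Omega$. Every ordered pair of shapes has a representative in $\cP$. We start the lowered coupling from a representative of $(\eta,\zeta)$ or of $(\zeta,\eta)$, according to a fair coin. Write $M_t$ and $J_t$ for the values of $M$ and $J$ at time $t$, and set
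\begin{equation*}
m(t):=\E[M_t],
\end{equation*}
where the expectation includes the coin. The function $m$ is non-increasing.

The proof rests on three lemmas. The first one shows that $m$ controls the total variation distance.

\begin{lem}\label{lem:Symmetry}
For every height functional $G$ and all $t\geq0$, we have $\E[G(g_t)-G(h_t)]=m(t)$. Moreover,
\begin{equation*}
\TV{P_t(\eta,\cdot)-P_t(\zeta,\cdot)}\leq n\,m(t).
\end{equation*}
\end{lem}

The second lemma is the key step. It states that, on average, the gap cannot stop fluctuating without being small.

\begin{lem}\label{lem:Fluctuation}
For all $t\geq0$, we have $\E[J_t]\geq|v|\,m(t)/D$.
\end{lem}

The third lemma turns fluctuations into decay. Define
\begin{equation*}
f(s):=s\log\big(e(D+1)/s\big)\quad\text{for }s\in(0,D+1],\qquad f(0):=0.
\end{equation*}
This function is concave and increasing, and it satisfies $s\leq f(s)\leq D+1$.

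\begin{lem}\label{lem:Entropy}
For all $\theta\in[0,1]$, we have $\cG f(M)\leq-\theta J+2\Lambda\theta^2M$ on $\cP$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:General} using Lemmas \ref{lem:Symmetry} to \ref{lem:Entropy}]
Let $U(t):=\E[f(M_t)]$ and $\tau:=8\Lambda D^2/v^2$. We apply Lemma \ref{lem:Entropy} with $\theta=|v|/(4\Lambda D)\leq1$. Together with Lemma \ref{lem:Fluctuation}, this yields
\begin{equation}\label{eq:ODE}
U'(t)\leq-\Big(\frac{\theta|v|}{D}-2\Lambda\theta^2\Big)m(t)=-\frac{m(t)}{\tau}.
\end{equation}
Set $\ell:=\log(en(D+1)/\varepsilon)$ and $T:=\tau\ell^2$, and suppose that $m(T)>\varepsilon/n$. Then $m(t)>\varepsilon/n$ for all $t\leq T$, and Jensen's inequality gives
\begin{equation*}
U(t)\leq f(m(t))\leq\ell\,m(t).
\end{equation*}
By \eqref{eq:ODE}, we get $U'\leq-U/(\tau\ell)$ on $[0,T]$. Therefore,
\begin{equation*}
m(T)\leq U(T)\leq(D+1)e^{-\ell}<\varepsilon/n,
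\end{equation*}
which is a contradiction. So $m(T)\leq\varepsilon/n$, and Lemma \ref{lem:Symmetry} shows that
\begin{equation*}
\TV{P_T(\eta,\cdot)-P_T(\zeta,\cdot)}\leq\varepsilon\qquad\text{for all }\eta,\zeta\in\Omega.
\end{equation*}
Averaging $\zeta$ over any stationary distribution $\mu$, we obtain $\TV{P_T(\eta,\cdot)-\mu}\leq\varepsilon$. Since $\varepsilon$ is arbitrary, $\mu$ is unique, and \eqref{eq:General} follows.
\end{proof}

\subsection{Proof of the auxiliary lemmas}

\begin{proof}[Proof of Lemma \ref{lem:Symmetry}]
Due to the coin, the shapes $[h_t]$ and $[g_t]$ have the same law, namely $\frac12(P_t(\eta,\cdot)+P_t(\zeta,\cdot))$. Since $G-\Phi$ is a function on $\Omega$, it has the same expectation at $g_t$ and at $h_t$. This is the first claim.

We apply it to the height functionals $h\mapsto h(x)$. As $g_t-h_t$ takes non-negative integer values,
\begin{equation*}
\P(h_t\neq g_t)\leq\sum_{x\in V}\E[g_t(x)-h_t(x)]=n\,m(t).
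\end{equation*}
Conditionally on either outcome of the coin, the two shapes form a coupling of $P_t(\eta,\cdot)$ and $P_t(\zeta,\cdot)$, in one order or the other. Hence, $\P(h_t\neq g_t)$ is at least the total variation distance between these measures.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Fluctuation}]
Fix a reference configuration $h^\ast\in\cH$, and define
\begin{equation*}
\Psi(h):=\frac1v\sum_{x\in V}w_x(h)\big(h(x)-h^\ast(x)\big).
\end{equation*}
By \eqref{eq:InfluenceSum}, $\Psi$ is a height functional. We claim that for all $(h,g)\in\cP$
\begin{equation}\label{eq:Key}
|v|\,\big|\Psi(g)-\Psi(h)\big|\leq D\,J(h,g).
\end{equation}
Let $y$ be a contact site, and put $a:=h(y)-h^\ast(y)=g(y)-h^\ast(y)$. The functions $\tilde h:=h-h^\ast-a$ and $\tilde g:=g-h^\ast-a$ vanish at $y$. By the definition of $D$, both are bounded by $D$ in absolute value. Using \eqref{eq:InfluenceSum} once more,
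\begin{equation}\label{eq:PsiDifference}
v\big(\Psi(g)-\Psi(h)\big)=\sum_{x\in V}\big(w_x(g)\tilde g(x)-w_x(h)\tilde h(x)\big).
\end{equation}
Let $J_x:=\sum_{i\colon x_i=x}r_i|\Delta_i|$. We show that the term for $x$ in \eqref{eq:PsiDifference} is at most $DJ_x$ in absolute value.

If $x$ is a contact site, then $\tilde g(x)=\tilde h(x)$, and $|w_x(g)-w_x(h)|\leq J_x$ by \eqref{eq:ZeroDrift}. If $x$ is not a contact site, the two copies move independently at $x$, and so
\begin{align*}
J_x&=\sum_{\pm}c_x^\pm(g)\big|\Phi(g\pm\one_x)-\Phi(g)\big|+\sum_{\pm}c_x^\pm(h)\big|\Phi(h\pm\one_x)-\Phi(h)\big|\\
&\geq|w_x(g)|+|w_x(h)|.
\end{align*}
In both cases, the required bound holds. Summing over $x$ proves \eqref{eq:Key}.

Now Lemma \ref{lem:Symmetry} with $G=\Psi$ gives $m(t)=\E[\Psi(g_t)-\Psi(h_t)]\leq D\,\E[J_t]/|v|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Entropy}]
Since $f$ is increasing and lowering decreases the gap,
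\begin{equation}\label{eq:DropLowering}
\cG f(M)\leq\sum_ir_i\big(f(M+\Delta_i)-f(M)\big).
\end{equation}
If $M=0$, then all $\Delta_i$ are non-negative. By \eqref{eq:ZeroDrift} they vanish, and the claim follows.

Now let $M>0$, and write $s=M+\Delta$ with $\Delta=\Delta_i$. A direct computation gives
\begin{equation*}
f(M)+f'(M)\Delta-f(s)=s\log(s/M)-s+M=\sup_{\lambda\in\R}\big(\lambda\Delta-M(e^\lambda-1-\lambda)\big).
\end{equation*}
We choose $\lambda=\theta\operatorname{sgn}(\Delta)$ and use that $e^\lambda-1-\lambda\leq\lambda^2$ for $|\lambda|\leq1$. This shows that
\begin{equation*}
f(M+\Delta)-f(M)\leq f'(M)\Delta-\theta|\Delta|+\theta^2M.
\end{equation*}
Insert this bound into \eqref{eq:DropLowering}. The first term sums to zero by \eqref{eq:ZeroDrift}, and $\sum_ir_i\leq2\Lambda$.
\end{proof}

\section{Lower bound on the speed on the torus}\label{sec:Speed}

We now turn to $\cH=\cH_{L,\rho}$ for an admissible slope $\rho$. Our goal is the following estimate.

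\begin{prop}\label{pro:Speed}
Let $F>0$. There exist $c,C>0$ such that for all $L\geq C$, every $(K,F)$-driven dynamics has speed $v\geq c$.
\end{prop}

We first collect some properties of $\cH$. Write $|x-y|$ for the graph distance on $\T_L$. Every vector $\pm e_i$ is a sum of elements of $\cE$. Hence, there is a constant $C_0\geq1$ with $|h(x+e_i)-h(x)|\leq C_0$ for all $h\in\cH$. In particular, the difference of two height functions is a $2C_0$-Lipschitz function on $\T_L$, and
\begin{equation}\label{eq:Diameter}
D\leq CL.
\end{equation}
For $h\in\cH$, the centered height $\hat h(x):=h(x)-\rho\cdot x$ is a function on $\T_L$. Conversely, for $\varphi\colon\T_L\to\R$, we set
\begin{equation*}
\langle\varphi\rangle(x):=\lfloor\rho\cdot x+\varphi(x)\rfloor,\qquad\gamma:=\frac{\delta}{2\max_{u\in\cE}\|u\|_1}.
\end{equation*}
If $\varphi$ is $2\gamma$-Lipschitz, then the increments of $\rho\cdot x+\varphi(x)$ along $u\in\cE$ are at most $\kappa(u)$. As $\kappa(u)$ is an integer and $L\rho\in\Z^d$, we get $\langle\varphi\rangle\in\cH$.

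\begin{proof}[Proof of Theorems \ref{thm:Growth} and \ref{thm:Driven} using Proposition \ref{pro:Speed}]
The reflection $h\mapsto-h$ replaces $\cE$, $\rho$ and $F$ by their negatives, and exchanges $p$ and $q$. So we may assume that $F>0$ and $p>q$. Theorem \ref{thm:Driven} follows from Theorem \ref{thm:General}, using $n=L^d$, the bound $\Lambda\leq2KL^d$, \eqref{eq:Diameter} and Proposition \ref{pro:Speed}.

The set $\cH$ is closed under pointwise maxima and minima. Let $h\leq g$ and $h(x)=g(x)$. If $h+\one_x\in\cH$, then $g+\one_x=g\vee(h+\one_x)\in\cH$. If $g-\one_x\in\cH$, then $h-\one_x=h\wedge(g-\one_x)\in\cH$. Thus, the dynamics in Theorem \ref{thm:Growth} is attractive. For $q>0$, it is $(K,F)$-driven with $H=0$, $F=\log(p/q)$ and a suitable $K$. For $q=0$, we run it together with the dynamics with rates $p$ and $p/2$, using the same initial state and the same clocks for upward moves. It then stays above the latter, so its speed is again at least $c$, and Theorem \ref{thm:General} applies.
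\end{proof}

For the rest of this section, we fix a $(K,F)$-driven dynamics with $F>0$.

\subsection{Estimates for the dynamics in a tent}

Let $\varphi$ be $\gamma$-Lipschitz, let $y\in\T_L$, and let $j\geq1$ be an integer. The \textbf{tent} over $\varphi$ at $y$ of height $j$ is the set
\begin{equation*}
I:=\{g\in\cH\colon b\leq g\leq\bar b\},\qquad\text{where }\ b:=\langle\varphi\rangle,\quad\bar b:=\big\langle\varphi+(j-\gamma|\cdot-y|)_+\big\rangle.
\end{equation*}
The \textbf{floor} $b$ and the \textbf{top} $\bar b$ belong to $\cH$, and $\bar b(y)=b(y)+j$. The \textbf{tent process} $(g_t)$ is the dynamics on $I$ in which all moves leaving $I$ are suppressed. By \eqref{eq:Driven}, it is reversible with respect to
\begin{equation*}
\pi(g)\propto\exp\Big(F\sum_{x}g(x)-H(g)\Big),\qquad g\in I.
\end{equation*}

\begin{lem}\label{lem:Tent}
There exist $j_0,c_0,C_1>0$ such that the following holds for every tent with $s:=\min(j,L)\geq j_0$.
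\begin{itemize}
\item[(i)] Started from the top, for all $T>0$,
\begin{equation*}
\P_{\bar b}\big(g_t(y)=b(y)\text{ for some }t\leq T\big)\leq(1+KT)\exp(-c_0js^d).
\end{equation*}
\item[(ii)] Started from the floor, if $j\leq L$ and $T\geq\exp(C_1j^d)$,
\begin{equation*}
\P_b\big(g_T(y)\leq b(y)+j/2\big)\leq2\exp(-c_0j^{d+1}).
\end{equation*}
\end{itemize}
\end{lem}

\begin{proof}
All elements of $I$ agree outside the ball $B:=\{z\colon|z-y|\leq j/\gamma\}$, which has at most $Cs^d$ sites. An element $g\in I$ is determined by $g(y)$ and by the increments of $g-b$ along a spanning tree of $B$. Together with \eqref{eq:Driven}, this gives
\begin{equation}\label{eq:Counting}
|I|\leq(j+1)e^{Cs^d}\qquad\text{and}\qquad|H(g)-H(g')|\leq Cs^d\quad\text{for all }g,g'\in I.
\end{equation}
Suppose that $g(y)\leq b(y)+j/2$. The function $\bar b-g$ is non-negative, $2C_0$-Lipschitz, and at least $j/2$ at $y$. It is therefore at least $j/4$ on the ball of radius $j/(8C_0)$ around $y$, so that $\sum_x(\bar b(x)-g(x))\geq cjs^d$. Summing over such $g$ and using \eqref{eq:Counting}, we find
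\begin{equation}\label{eq:Equilibrium}
\frac{\pi\big(g(y)\leq b(y)+j/2\big)}{\pi(\bar b)}\leq(j+1)\exp\big(Cs^d-cFjs^d\big)\leq\exp(-c_0js^d)
\end{equation}
for a suitable $c_0>0$, provided that $j_0$ is large enough.

For (i), let $A:=\{g\in I\colon g(y)=b(y)\}$. In the stationary process, the expected numbers of entries to $A$ and of exits from $A$ during $[0,T]$ are equal. The set $A$ can only be left by an upward move at $y$, so both numbers are at most $KT\pi(A)$. Hence, the stationary process visits $A$ by time $T$ with probability at most $(1+KT)\pi(A)$. Conditioning on $g_0=\bar b$ increases this probability at most by the factor $1/\pi(\bar b)$, and (i) follows from \eqref{eq:Equilibrium}.

For (ii), we bound the relaxation time by a path argument. We first check that every $g\in I\setminus\{\bar b\}$ has an upward move within $I$. Among the sites with $g(z)<\bar b(z)$, choose one which minimizes $\hat g(z)$. If $g+\one_z\notin\cH$, then $g(z)-g(z-u)=\kappa(u)$ for some $u\in\cE$. This implies $\hat g(z-u)\leq\hat g(z)-\delta$ as well as
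\begin{equation*}
\bar b(z-u)\geq\bar b(z)-\kappa(u)>g(z)-\kappa(u)=g(z-u),
\end{equation*}
contradicting the choice of $z$.

Consequently, each $g\in I$ is joined to $\bar b$ by a path of fewer than $|I|$ upward moves. By \eqref{eq:Counting} and since $F>0$, every state $g'$ on this path satisfies $\pi(g)\leq e^{Cj^d}\pi(g')$. For any $\psi\colon I\to\R$, the Cauchy--Schwarz inequality along these paths yields
\begin{align*}
\operatorname{Var}_\pi(\psi)&\leq\sum_{g\in I}\pi(g)\big(\psi(g)-\psi(\bar b)\big)^2\\
&\leq K|I|^2e^{Cj^d}\sum_{g',z\colon g',\,g'+\one_z\in I}\pi(g')c_z^+(g')\big(\psi(g'+\one_z)-\psi(g')\big)^2.
\end{align*}
The last sum is the Dirichlet form of the tent process. Its relaxation time thus satisfies $t_{\textup{rel}}\leq e^{Cj^d}$. Moreover, $\pi(b)\geq e^{-Cj^{d+1}}$, by \eqref{eq:Counting} and because $\sum_x(\bar b(x)-b(x))\leq j|B|$. The standard spectral bound for reversible chains \cite[Chapter 20]{LP} gives
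\begin{equation*}
\TV{\P_b(g_T\in\cdot\,)-\pi}\leq\pi(b)^{-1/2}e^{-T/t_{\textup{rel}}}\leq\exp(-c_0j^{d+1})
\end{equation*}
for $T\geq\exp(C_1j^d)$, if $C_1$ is large enough. Combining this with \eqref{eq:Equilibrium} proves (ii).
\end{proof}

To compare the interface with tent processes, we construct all of them on one probability space. Each site and each direction $\pm$ receives an independent Poisson clock of rate $K$, and each ring carries an independent uniform mark in $[0,K]$. A process performs the corresponding move if the mark is smaller than its current rate for this move.

\begin{lem}\label{lem:Comparison}
Let $(g_t)$ be a tent process with floor $b$ and $g_0\leq h_0$. Let $\sigma$ be the first time at which $h_t\geq b$ fails. Then $g_t\leq h_t$ for all $t<\sigma$.
\end{lem}

\begin{proof}
The order can only be broken at a site $z$ with $g(z)=h(z)$. By \eqref{eq:Attractive}, an upward move of $g$ at $z$ is accompanied by one of $h$. Likewise, a downward move of $h$ at $z$ is accompanied by one of $g$, unless the latter is suppressed. In that case $g(z)=b(z)$, and the move of $h$ takes place at time $\sigma$.
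\end{proof}

\subsection{Proof of Proposition \ref{pro:Speed}}

The next lemma shows that within a constant time, each site is likely to rise well above the lowest initial heights in its neighborhood.

\begin{lem}\label{lem:Drift}
Let $a\geq C$ be an integer, let $T:=\exp(C_1(4a)^d)$, and assume that $L\geq4a$. Then for all $h\in\cH$ and $x\in\T_L$,
\begin{equation*}
\E_h\big[e^{-\hat h_T(x)}\big]\leq9e^{-a}\sum_{z\in\T_L}e^{-\hat h(z)-\gamma|x-z|/2}.
\end{equation*}
\end{lem}

\begin{proof}
Define
\begin{equation*}
\lambda:=\min_{z\in\T_L}\big(\hat h(z)+\gamma|x-z|/2\big)\qquad\text{and}\qquad b_\ast:=\big\langle\lambda-\gamma|x-\cdot|/2\big\rangle,
\end{equation*}
so that $b_\ast\leq h$. For integers $k\geq a$, let
\begin{equation*}
\varphi_k:=\lambda-k-\gamma|x-\cdot|\qquad\text{and}\qquad b_k:=\langle\varphi_k\rangle.
\end{equation*}
Note that $b_k\leq b_\ast$ and $b_k(x)=b_\ast(x)-k$. Let $\sigma_k$ be the first time at which $h_t\geq b_k$ fails.

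We first show that the interface is unlikely to fall below $b_k$. For each $y\in\T_L$, consider the tent over $\varphi_k$ at $y$ of height $j_y:=k+\lfloor\gamma|x-y|/2\rfloor$. By the triangle inequality,
\begin{equation*}
(j_y-\gamma|z-y|)_+\leq k+\gamma|x-z|/2\qquad\text{for all }z\in\T_L.
\end{equation*}
Hence, the top of this tent lies below $b_\ast$, and thus below $h$. We start the tent process from its top. Suppose that $\sigma_k\leq T$, and that the move at time $\sigma_k$ occurs at $y$. Just before this move, the interface has height $b_k(y)$ at $y$. By Lemma \ref{lem:Comparison}, so does the tent process for $y$. Since $\min(j_y,L)\geq a$, Lemma \ref{lem:Tent}(i) and a union bound give
\begin{equation*}
\P_h(\sigma_k\leq T)\leq(1+KT)\sum_{y\in\T_L}\exp(-c_0j_ya^d)\leq C(1+KT)\exp(-c_0ka^d).
\end{equation*}
Recall that $T=\exp(C_1(4a)^d)$. For $a$ large enough, we conclude that
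\begin{equation}\label{eq:NoFall}
\P_h(\sigma_k\leq T)\leq e^{-3k}\qquad\text{for all }k\geq a.
\end{equation}

Next, we show that the interface rises at $x$. Consider the tent over $\varphi_a$ at $x$ of height $4a$, and start the tent process from its floor $b_a\leq h$. For large $a$, Lemma \ref{lem:Tent}(ii) shows that
\begin{equation*}
g_T(x)>b_a(x)+2a=b_\ast(x)+a
\end{equation*}
with probability at least $1-e^{-3a}$. On the event $\{\sigma_a>T\}$, we have $h_T\geq g_T$ by Lemma \ref{lem:Comparison}. Together with \eqref{eq:NoFall}, we see that $X:=h_T(x)-b_\ast(x)$ satisfies
\begin{equation*}
\P_h(X\leq a)\leq2e^{-3a}\qquad\text{and}\qquad\P_h(X<-k)\leq e^{-3k}\quad\text{for all }k\geq a.
\end{equation*}
It follows that
\begin{equation*}
\E_h[e^{-X}]\leq e^{-a}+2e^{a}e^{-3a}+\sum_{k\geq a}e^{k+1}e^{-3k}\leq3e^{-a}.
\end{equation*}
Finally, $\hat h_T(x)\geq X+\lambda-1$, and $e^{-\lambda}$ is one of the terms of the sum in the statement of the lemma.
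\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:Speed}]
Let $S:=\sum_{z\in\Z^d}e^{-\gamma\|z\|_1/2}<\infty$. Fix $a$ so large that Lemma \ref{lem:Drift} applies and $9Se^{-a}\leq e^{-1}$. Neither $a$ nor $T$ depends on $L$. Set $W(h):=\sum_{x\in\T_L}e^{-\hat h(x)}$. For $L\geq4a$, summing the bound of Lemma \ref{lem:Drift} over $x$ gives
\begin{equation*}
\E_h[W(h_T)]\leq e^{-1}W(h)\qquad\text{for all }h\in\cH.
\end{equation*}
By the Markov property, $\E_h[W(h_{kT})]\leq e^{-k}W(h)$ for all integers $k\geq1$. Jensen's inequality yields $\E_h[\hat h_{kT}(x)]\geq k-\log W(h)$. Letting $k\to\infty$, we obtain $v\geq1/T$.
\end{proof}

\section{Marked graphs and sharpness of the upper bound}\label{sec:Marked}

\subsection{Proof of Corollary \ref{cor:Marked}}

Let $\nu_0$ be the initial marking. For $h\in\Z^V$ and an arc $\alpha$ from $x$ to $y$, set
\begin{equation*}
\nu_h(\alpha):=\nu_0(\alpha)+h(x)-h(y),
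\end{equation*}
and let $\cH:=\{h\in\Z^V\colon\nu_h\geq0\}$. Since the graph is connected, $\nu_h$ determines $[h]$, and conversely. Firing $x$ corresponds to the move $h\to h+\one_x$, and it is possible exactly when this move is allowed. The chain of markings is therefore the shape process with $c_x^+(h)=r_x$ for allowed moves and $c_x^-=0$. The set $\cH$ is closed under pointwise maxima, so the dynamics is attractive, as in the proof of Theorem \ref{thm:Growth}.

Summing the constraints along a simple directed path from $x$ to $y$, we get $h(y)-h(x)\leq N$ for all $h\in\cH$. Hence, $\Omega$ is finite and $D\leq2N$. Clearly, $\Lambda\leq rn$.

The number of tokens on a directed cycle does not depend on $h$. By liveness, the arcs without tokens thus form an acyclic graph. This graph has a vertex without incoming arcs, and such a vertex can fire. So the total firing rate is at least $1$ in every state, and $v\geq1/n$. The corollary now follows from Theorem \ref{thm:General}. \qed

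\subsection{Sharpness of Theorem \ref{thm:General}}\label{sec:Sharp}

We give three examples, in which all positive rates are equal to $1$.

First, consider two vertices joined by one arc in each direction, with $N$ tokens in total. The number of tokens on one arc performs a simple random walk on $\{0,\dots,N\}$, so $\tmix(1/4)$ is of order $N^2$. Here, $\Lambda\leq2$, $D=N$ and $v=N/(N+1)$.

Second, consider a single token on a directed cycle of length $n$. Its position is a Poisson process modulo $n$, so $\tmix(1/4)$ is of order $n^2$. Here, $\Lambda=D=1$ and $v=1/n$.

Suppose now that $\tmix(1/4)$ is bounded by $\Lambda^{\alpha_1}D^{\alpha_2}|v|^{-\alpha_3}$ for all attractive dynamics, up to a constant and a power of $\log(2nD)$. The two examples show that $\alpha_2\geq2$ and $\alpha_3\geq2$. Multiplying all rates by a constant shows that $\alpha_1=\alpha_3-1\geq1$. Thus, none of the three powers in \eqref{eq:General} can be lowered.

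Third, let $V$ be the disjoint union of two sets $V_1$ and $V_2$ of size $k\geq2$. Impose $h(x)-h(y)\in\{0,1\}$ for all $x\in V_1$ and $y\in V_2$, and give rate $1$ to all allowed moves in both directions. This dynamics is attractive, with $D\leq2$ and $\Lambda\leq2k$. The shape process is reversible with respect to the uniform distribution, and $v=0$. Every height function is constant on $V_1$ or on $V_2$. Consequently, the shape process is the random walk on two $k$-dimensional hypercubes which share two vertices. The set of shapes which are not constant on $V_1$ has $2^k-2$ elements, has measure at most $1/2$, and can be left along only $2k$ edges. By the bottleneck bound \cite[Chapter 7]{LP}, the mixing time is at least of order $2^k/k$. Hence, no bound polynomial in $n$, $\Lambda$ and $D$ holds for general attractive interfaces with $v=0$.

\end{document}
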